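\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Wb}{\overline{W}}

\begin{document}
\title[Degrees of Lipschitz Maps]{Degrees of Lipschitz Maps to Simply Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I determine the exponent with which the largest degree of an $L$-Lipschitz
self-map of a closed, simply connected $n$-manifold grows. It is a rational
number, computed from the derivations of the minimal model. For non-formal
manifolds it is at most $n-\frac13$, and this bound is sharp. I also prove that
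$L$-Lipschitz maps from any fixed closed manifold to a non-formal, simply
connected one have degree $O(L^{\beta})$ for some $\beta<n$.
\end{abstract}
\maketitle

\emph{MSC-class}: 53C23, 55P62, 55M25.

\tableofcontents

\section*{Introduction}

Let $M$ be a closed, oriented Riemannian manifold of dimension $n$, and let
$D_{M}(L)$ be the largest absolute value of the degree of an $L$-Lipschitz map
$M\longrightarrow M$. Comparing volumes gives $D_{M}(L)\leq L^{n}$, and this is
the right order of growth for a sphere. The problem of finding the growth of
$D_{M}$ for other manifolds goes back to Gromov \cite{g78}, \cite[Chapter 2]{g99}.
For simply connected $M$, the work of Berdnikov and Manin on scalable
spaces \cite{bm22} and that of Berdnikov, Guth and Manin \cite{bgm24} give the
following picture:

\begin{enumerate}
\item if $M$ is formal, in the sense of rational homotopy theory, then
$D_{M}(L)$ is $L^{n}$ up to a power of $\log L$, and the logarithmic loss is
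absent exactly when $M$ is scalable;

\item if $M$ is not formal, then $D_{M}(L)=O(L^{a})$ for some $a<n$.
\end{enumerate}

The second statement is only an upper bound. It leaves open what the exponent
of growth is, whether $\log D_{M}(L)/\log L$ converges at all, and how close to
$n$ it can come. Lower bounds require a supply of self-maps. These are known to
exist in abundance on spaces with positive weights \cite{bmss98,m22}, but a
simply connected manifold need not have positive weights.

In this paper I compute the exponent for every simply connected $M$. Consider
the endomorphisms $E$ of $H^{\bullet}(M;\Q)$ which are induced by derivations
of the minimal model of $M$, are diagonalizable over $\Q$, and have their
eigenvalues on $H^{k}$ in the interval $[0,k]$ for all $k$. Let $\alpha(M)$ be
the supremum of their eigenvalues on $H^{n}$. The results are as follows.

\begin{enumerate}
\item \emph{The exponent} (Theorem \ref{TheorMain}). For every $\varepsilon>0$
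there is $c>0$ such that
\[
c\,L^{\alpha(M)-\varepsilon}\leq D_{M}(L)\leq L^{\alpha(M)}\quad\text{for all }L\geq1.
\]
The number $\alpha(M)$ is rational, and it depends only on the rational
homotopy type of $M$.

\item \emph{A gap} (Theorem \ref{TheorGap}). If $M$ is not formal, then
$\alpha(M)\leq n-\frac13$. Equality occurs for $n=7$ and for every $n\geq9$.

\item \emph{Other domains} (Theorem \ref{TheorDom}). If $M$ is not formal and
$N$ is any closed, connected, oriented Riemannian $n$-manifold, then
$L$-Lipschitz maps $N\longrightarrow M$ have degree $O(L^{\beta})$ for some
$\beta<n$.
\end{enumerate}

I do not determine the subpolynomial factor in $D_{M}(L)$, nor the best value of
$\beta$ for a given $N$.

As in \cite{bgm24}, the upper bound for self-maps comes from their eigenvalues
in cohomology. The point is to keep track of the arithmetic of these
eigenvalues, because the constraints so obtained turn out to be the only ones.
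A map between different manifolds has no eigenvalues. In that case I
differentiate a family of morphisms of models, and use Poincar\'{e} duality to
turn the derivative into a derivation of the model of $M$.

There are five sections and an appendix. Section \ref{SecWeights} is algebraic:
it introduces $\alpha(M)$ and proves its rationality and the gap. Section
\ref{SecUpper} contains the upper bound. In Section \ref{SecReal} I construct
self-maps with a prescribed action on cohomology. In Section \ref{SecLip} I
deform them so that their iterates have nearly optimal Lipschitz constants,
which gives the lower bound. Section \ref{SecDom} deals with other domains. It
relies on a finite dimensional family of morphisms, constructed in Appendix
\ref{ApFam}.

\subsection*{Conventions and notations}

All manifolds are smooth, closed, connected, oriented and Riemannian. The
manifold $M$ is simply connected, of dimension $n\geq2$. I write
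$H^{k}:=H^{k}(M;\Q)$, $H_{k}:=H_{k}(M;\Q)$ and $H:=\bigoplus_{k}H^{k}$.

DG algebras are graded commutative. For rational homotopy theory I refer to
\cite{s77,fht01}. The minimal model of $M$ over $\Q$ is $(A,d)=(\Lambda V,d)$,
and I identify $H(A)$ with $H$. The space $V$ is concentrated in degrees
$\geq2$ and is finite dimensional in each degree. The subalgebra generated by
the elements of degree $\leq k$ is denoted by $A(k)$. Thus $dV^{k}\subset
A(k-1)$, and $H^{k}(A(n))=H^{k}$ for $k\leq n$. A self-map of $M$ is modelled
by an endomorphism of $A$, which is an automorphism if it is bijective on $H$.
Conversely, every endomorphism of $A$ models a map from $M$ to its
rationalization $M_{\Q}$.

Norms on finite dimensional vector spaces are Euclidean and are fixed once and
for all. Pulling back differential forms shows that, for any manifold $N$, there
is a constant $C$ such that every $L$-Lipschitz map $f:N\longrightarrow M$
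satisfies
\begin{equation}
\Vert f^{\ast}:H^{k}(M;\R)\longrightarrow H^{k}(N;\R)\Vert\leq CL^{k}
\label{Basic}
\end{equation}
(see \cite{g78}). If $N=M$, one can apply (\ref{Basic}) to all iterates of $f$.
It follows that
\begin{equation}
|\lambda|\leq L^{k}\quad\text{for every complex eigenvalue }\lambda\text{ of }f^{\ast}\text{ on }H^{k}.
\label{Spec}
\end{equation}

\section{Weights on Minimal Models\label{SecWeights}}

\subsection{Closed Derivations}

A \emph{closed derivation} of a DG algebra is a derivation of degree $0$
commuting with the differential. Denote by $\mathfrak{g}\subset\mathrm{End}\,H$
the vector space of endomorphisms induced by closed derivations of $A$.

\begin{remark}
\label{RemExt}A closed derivation of $A$ preserves every $A(k)$. Conversely, a
closed derivation $\theta$ of $A(n)$ extends to $A$, by induction on the degree
of the generators. Indeed, if $v\in V^{k}$ with $k>n$, then $\theta(dv)$ is a
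cocycle of degree $>n$, and one takes for $\theta(v)$ any primitive of it. The
closed derivations of $A(n)$ are the solutions of a finite system of linear
equations over $\Q$. Hence every closed derivation of $A\otimes\R$ induces an
element of $\mathfrak{g}\otimes\R$.
\end{remark}

\begin{definition}
A \emph{weight} on $M$ is an element of $\mathfrak{g}$ which is diagonalizable
over $\Q$.
\end{definition}

\begin{proposition}
\label{PropGrad}Let $E$ be a weight. There is a decomposition
$A=\bigoplus_{w}A_{w}$ into subcomplexes, indexed by finite sums of eigenvalues
of $E$, such that $A_{w}A_{w^{\prime}}\subset A_{w+w^{\prime}}$ and
$H(A_{w})=\ker(E-w)$.
\end{proposition}

\begin{proof}
Let $\theta$ be a closed derivation inducing $E$. I claim that every eigenvalue
of $\theta$ on $A(k)$ is a sum of eigenvalues of $E$. The sequence
\[
H^{k}\longrightarrow A^{k}/A(k-1)^{k}\overset{d}{\longrightarrow}H^{k+1}(A(k-1))
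\]
is exact and $\theta$-equivariant. So an eigenvalue on the indecomposables of
degree $k$ is an eigenvalue on $H^{k}$ or on $A(k-1)$, and the claim follows by
induction. In particular all eigenvalues of $\theta$ are rational. Take for
$A_{w}$ the generalized eigenspaces of $\theta$.
\end{proof}

\subsection{Admissible Weights}

\begin{definition}
A weight $E$ is \emph{admissible} if, for every $k$, its eigenvalues on $H^{k}$
lie in $[0,k]$. Its eigenvalue on $H^{n}$ is denoted by $|E|$. Put
\[
\alpha(M):=\sup\{|E|:E\text{ is an admissible weight on }M\}.
\]
\end{definition}

The zero weight is admissible, so $0\leq\alpha(M)\leq n$. By definition,
$\alpha(M)$ depends only on $A$.

\begin{proposition}
\label{PropRat}The supremum $\alpha(M)$ is attained. In particular, it is rational.
\end{proposition}

\begin{proof}
Let $E$ be admissible. Choose free generators $v_{1},\ldots,v_{m}$ of $A(n)$,
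in order of increasing degree, which are homogeneous for the decomposition in
Proposition \ref{PropGrad}. Their number and their degrees do not depend on
$E$. For $w\in\Q^{m}$, let $\theta_{w}$ be the derivation with
$\theta_{w}v_{i}=w_{i}v_{i}$. It multiplies a monomial $v^{a}$ by
$\langle a,w\rangle$. It is closed iff
\[
w_{i}=\langle a,w\rangle\quad\text{whenever }v^{a}\text{ occurs in }dv_{i}.
\]
By Remark \ref{RemExt}, the closed $\theta_{w}$ induce weights $E_{w}$, and $E$
is one of these. They are simultaneously diagonalizable, and their common
eigenvalues on $H^{k}$ have the form $\langle a,w\rangle$ for monomials $v^{a}$
of degree $k$.

Maximizing $|E_{w}|$ over the admissible $E_{w}$ is therefore a linear program
with integer coefficients. It is feasible and bounded, so it has a rational
optimal solution, and its value is at least $|E|$. The data of the program are
exponent vectors of monomials of degree $\leq n+1$ and integers between $0$ and
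$n$. Hence only finitely many programs occur as $E$ varies, and $\alpha(M)$ is
the largest of their values.
\end{proof}

\begin{example}
[Part I]\label{ExI}Let $m\geq1$. Pull back the unit tangent bundle of
$S^{2m+2}$ along a degree one map $S^{2}\times\mathbb{CP}^{m}\longrightarrow
S^{2m+2}$. The total space $M_{m}$ is simply connected, of dimension $n=4m+3$.
Its minimal model is $\Lambda(x,y,a,b,c)$, where $x,y$ have degree $2$ and
\[
da=x^{2},\quad db=xy^{m},\quad dc=y^{m+1}.
\]
Giving $x,y$ arbitrary rational eigenvalues $p,q$ defines a weight, and every
weight arises in this way after a change of generators. Indeed, for $m=1$ the
ideal $(x^{2},xy^{m},y^{m+1})$ is invariant under all linear changes of $x,y$.
For $m\geq2$, the class $x$ spans the only line in $H^{2}$ with square zero, so
it is an eigenvector, and the ideal is invariant under $y\longmapsto y+sx$,
$s\in\Q$. In both cases one can take $x,y$ homogeneous, and then choose
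homogeneous primitives $a,b,c$.

By the Gysin sequence, $H$ has a basis consisting of the classes $x^{i}y^{j}$
with $(i,j)\neq(1,m)$, and of classes with leading terms $bx^{i}y^{j}$ with
$(i,j)\neq(0,0)$. Here $0\leq i\leq1$ and $0\leq j\leq m$. So the weight is
admissible iff
\[
0\leq p,q\leq2,\quad2p+mq\leq2m+3,\quad p+(m+1)q\leq2m+3,
\]
and its eigenvalue on $H^{n}$ is $2p+2mq$. Adding $m$ times the last inequality
to the previous one gives $(m+2)(p+mq)\leq(m+1)(2m+3)$. Equality holds for
$p=q=(2m+3)/(m+2)$. Hence
\[
\alpha(M_{m})=n-\frac{m}{m+2}.
\]
\end{example}

\subsection{Weights and Formality}

I use two facts about $C_{\infty}$ algebras. A contraction of the complex $A$
onto $H$ determines a $C_{\infty}$ structure $\mu_{k}:H^{\otimes k}
\longrightarrow H$, $k\geq2$. The operation $\mu_{k}$ has degree $2-k$, and it
is a sum of compositions of the product of $A$ with the maps of the contraction
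\cite{cg08}. If $\mu_{k}=0$ for all $k\geq3$, then $M$ is formal \cite{k09}.

\begin{theorem}
\label{TheorGap}If $M$ is formal, then $\alpha(M)=n$. Otherwise
$\alpha(M)\leq n-\frac13$.
\end{theorem}

\begin{proof}
If $M$ is formal, then $A$ is the bigraded model of $H$ \cite{hs79}. This means
that $A$ has a second grading, which is lowered by one by $d$, and whose degree
$0$ part carries all the cohomology. The sum of the two gradings is preserved
by $d$. It defines the weight which is multiplication by $k$ on $H^{k}$.

Now let $E$ be admissible, with $\delta:=n-|E|<\frac13$. I have to show that
$M$ is formal. For a non-zero class $x\in H^{k}$ with $Ex=wx$, put $u(x):=k-w$.
Then $u(x)\geq0$. By Poincar\'{e} duality there is an eigenvector
$x^{\prime}\in H^{n-k}$ with $xx^{\prime}\neq0$. Since $E$ is a derivation of
$H$, one has $u(x)+u(x^{\prime})=\delta$. Thus $0\leq u(x)\leq\delta$.

Contract each complex $A_{w}$ of Proposition \ref{PropGrad} separately. The
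resulting operations $\mu_{k}$ preserve the grading by $w$. Let $k\geq3$, and
suppose that $y=\mu_{k}(x_{1},\ldots,x_{k})$ is non-zero for some homogeneous
eigenvectors $x_{i}$. Then
\[
0\leq u(y)=u(x_{1})+\cdots+u(x_{k})+2-k\leq k\delta+2-k<2-\tfrac{2}{3}k\leq0,
\]
which is absurd. So $\mu_{k}=0$ for all $k\geq3$.
\end{proof}

\section{The Upper Bound for Self-Maps\label{SecUpper}}

For a prime $p$ and a non-zero algebraic number $\lambda$, put
\[
h_{p}(\lambda):=\frac{\mathrm{ord}_{p}\,\mathrm{N}_{F/\Q}(\lambda)}{[F:\Q]},
\]
where $F$ is any number field containing $\lambda$. This is a Galois invariant
homomorphism $\overline{\Q}{}^{\times}\longrightarrow\Q$, which is non-negative
on algebraic integers. Moreover, $\sum_{p}h_{p}(\lambda)\log p$ is the average
of $\log|\lambda^{\prime}|$ over the conjugates $\lambda^{\prime}$ of $\lambda$.

\begin{proposition}
\label{PropUpper}If $f:M\longrightarrow M$ is $L$-Lipschitz and $L\geq1$, then
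$|\deg f|\leq L^{\alpha(M)}$.
\end{proposition}

\begin{proof}
One may assume that $|\deg f|>1$, so that $L>1$. By Poincar\'{e} duality,
$f^{\ast}$ is bijective on $H$. Hence $f$ is modelled by an automorphism of
$A$. Let $B_{\lambda}\subset A\otimes\overline{\Q}$ be its generalized
eigenspaces. They are subcomplexes, and $B_{\lambda}B_{\lambda^{\prime}}\subset
B_{\lambda\lambda^{\prime}}$. Therefore multiplication by $h_{p}(\lambda)$ on
$B_{\lambda}$ is a closed derivation. It is defined over $\Q$, because $h_{p}$
is Galois invariant. This gives commuting weights $E_{p}$. Only finitely many
of them are non-zero, and I discard the others.

Consider the polyhedron of real vectors $(c_{p})$ such that
\[
c_{p}\geq0,\qquad\sum_{p}c_{p}h_{p}(\lambda)\leq k\quad\text{for all }k
\text{ and all eigenvalues }\lambda\text{ of }f^{\ast}\text{ on }H^{k}.
\]
The eigenvalues of $f^{\ast}$ are algebraic integers. So every rational point
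of the polyhedron gives an admissible weight $\sum_{p}c_{p}E_{p}$. The linear
function $\sum_{p}c_{p}h_{p}(\deg f)$ is bounded above by $n$ on the
polyhedron, and all coefficients are rational. It thus attains its maximum at a
rational point, and this maximum is at most $\alpha(M)$.

All conjugates of an eigenvalue on $H^{k}$ are eigenvalues on $H^{k}$. In view
of (\ref{Spec}), the point $c_{p}=\log p/\log L$ belongs to the polyhedron. The
value of the linear function at this point is $\log|\deg f|/\log L$.
\end{proof}

\section{Realization of Weights by Self-Maps\label{SecReal}}

An admissible weight may have the eigenvalue $0$ in positive degrees, so the
realization theorems for positive weights \cite{bmss98,m22} do not apply. I use
nilpotent simplicial groups instead, in the spirit of Wilkerson's work on
self-equivalences \cite{w76}.

Let $K$ be a finite simplicial set with one vertex, homotopy equivalent to $M$,
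and let $G$ be its Kan loop group. I need the following facts (see \cite{c71}
for the first three).

\begin{enumerate}
\item Each group $G_{i}$ is free of finite rank, and $G$ is generated, as a
simplicial group, by finitely many elements. The abelianization satisfies
$\pi_{k-1}(G^{\mathrm{ab}}\otimes\Q)=H_{k}$ for $k\geq1$.

\item Homomorphisms from $G$ to a simplicial group $\Gamma$ correspond to maps
from $K$ to the classifying complex $\Wb\Gamma$. The map $K\longrightarrow\Wb G$
is a weak equivalence, and $\Wb$ takes surjections to Kan fibrations.

\item Since $K$ is simply connected, the connectivity of the terms of the lower
central series of $G$ tends to infinity. This is Curtis' theorem \cite{c65}.

\item A finitely generated, torsion free, nilpotent group embeds in its Malcev
completion, which is the exponential of a finite dimensional nilpotent Lie
algebra over $\Q$. There are polynomial coordinates on this Lie algebra in which
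the original group is the set of integer points \cite{m49}.
\end{enumerate}

\begin{proposition}
\label{PropReal}Let $E$ be a weight whose eigenvalues are non-negative
integers. There is an integer $b\geq1$ such that, for every positive integer
$t\equiv1\pmod b$, some map $f_{t}:M\longrightarrow M$ acts on $H$ as $t^{E}$.
\end{proposition}

\begin{proof}
Denote the transpose of $E$ by the same letter. By Curtis' theorem, there is a
quotient $\Gamma$ of $G$ by a term of its lower central series such that
$j:K\longrightarrow\Wb\Gamma$ is $(n+1)$-connected. Let $\Gamma_{\Q}$ be the
degreewise Malcev completion of $\Gamma$, let $\mathfrak{l}$ be its simplicial
Lie algebra, and let $B=G^{\mathrm{ab}}\otimes\Q$ be its abelianization. The
complex $\Wb B$ is equivalent to the product of the Eilenberg-MacLane spaces
$K(H_{k},k)$, so
\begin{equation}
\lbrack K,\Wb B]=\prod_{k\geq1}\mathrm{Hom}(H_{k},H_{k}), \label{EM}
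\end{equation}
and the canonical map corresponds to the identity.

By Proposition \ref{PropGrad}, multiplication by $2^{w}$ on $A_{w}$ is an
automorphism of $A$. It models a map $M\longrightarrow M_{\Q}$ inducing
$2^{E}$. The space $\Wb\Gamma_{\Q}$ is rational, because it is a finite tower of
principal fibrations whose fibers are simplicial $\Q$-vector spaces. So the
canonical map $K\longrightarrow\Wb\Gamma_{\Q}$ factors, up to homotopy, through
$M_{\Q}$. Composing, one gets a map $K\longrightarrow\Wb\Gamma_{\Q}$ whose image
in (\ref{EM}) is $2^{E}$.

By the Dold-Kan correspondence, $B=B^{\prime}\oplus B^{\prime\prime}$, where
the normalized complex of $B^{\prime}$ has zero differential and
$B^{\prime\prime}$ is contractible. Let $\Delta$ be the endomorphism of $B$
given by $2^{E}$ on $B^{\prime}$ and by the identity on $B^{\prime\prime}$.
Since $\Wb\Gamma_{\Q}\longrightarrow\Wb B$ is a fibration, the map just
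constructed can be deformed until its projection to $\Wb B$ is \emph{equal} to
the canonical map followed by $\Wb\Delta$. The corresponding homomorphism
$G\longrightarrow\Gamma_{\Q}$ factors through $\Gamma$. It extends to an
endomorphism $\psi$ of $\Gamma_{\Q}$, or equivalently of $\mathfrak{l}$, with
abelianization $\Delta$.

In each simplicial degree, the eigenvalues of $\psi$ on $\mathfrak{l}$ are
products of eigenvalues of $\Delta$. So they have the form $2^{w}$, with $w$ a
non-negative integer. The generalized eigenspaces define a grading
$\mathfrak{l}=\bigoplus_{w\geq0}\mathfrak{l}_{w}$ of simplicial Lie algebras.
Let $\psi_{t}$ be the endomorphism of $\Gamma_{\Q}$ which acts as $t^{w}$ on
$\mathfrak{l}_{w}$. It induces $t^{E}$ on the homotopy groups of $B$.

Let $\gamma$ be one of the finitely many generators of $\Gamma$. The coordinates
of $\psi_{t}(\gamma)$ are polynomials in $t$ with rational coefficients, and
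they take integer values at $t=1$. Let $b$ be a common denominator of all these
coefficients. For $t\equiv1\pmod b$ the values are again integers, so
$\psi_{t}(\Gamma)\subset\Gamma$. Since $j$ is $(n+1)$-connected and
$\dim M=n$, there is a self-map $f_{t}$ with $j\circ f_{t}\simeq\Wb\psi_{t}\circ
j$. Projecting to (\ref{EM}) shows that $f_{t}$ induces $t^{E}$.
\end{proof}

\section{Lipschitz Representatives\label{SecLip}}

Proposition \ref{PropReal} says nothing about Lipschitz constants. I will deform
$f_{t}$ so that it expands in a controlled way wherever it does not lower the
dimension of a simplex. This is enough to control its iterates. The method of
packing preimages of cells is the one used for formal spaces in
\cite{bm22,bgm24}. The idea of realizing a chain map without geometric
cancellations, in order to study iterates, goes back to Shub and Sullivan
\cite{ss75}.

Fix a smooth triangulation $X$ of $M$ and a vertex $x_{0}$. Give $X$ the path
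metric in which all simplices are regular with unit edges. It is bi-Lipschitz
equivalent to $M$. Denote by $X^{k}$ the $k$-skeleton, by $C_{k}$ the group of
integral $k$-chains, and by $\Vert\cdot\Vert_{1}$ the sum of the absolute values
of the coefficients of a chain.

\subsection{Cellular Maps}

\begin{proposition}
\label{PropChain}There is a constant $C$, depending only on $X$, with the
following property. Every map $f:X\longrightarrow X$ is homotopic to a cellular
map $h$ such that $h(X^{1})=\{x_{0}\}$ and
\[
\Vert h_{\#}\sigma\Vert_{1}\leq C\,(1+\Vert f_{\ast}|_{H_{k}}\Vert)
\]
for all $k\geq2$ and all $k$-simplices $\sigma$.
\end{proposition}

\begin{proof}
As $X$ is simply connected, there is a cellular map $e\simeq\mathrm{id}$ with
$e(X^{1})=\{x_{0}\}$. Fix it. Make $f$ cellular with $f(x_{0})=x_{0}$, and put
$h_{0}:=f\circ e$. Let $C^{\prime}:=C_{\bullet}(X,X^{1})$, and let
$C^{\prime\prime}$ be the subcomplex of $C_{\bullet}$ consisting of the
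$2$-cycles and of all chains of dimension $\geq3$. Then $(h_{0})_{\#}$ is a
chain map $C^{\prime}\longrightarrow C^{\prime\prime}$. It induces
$f_{\ast}e_{\ast}:H_{k}(C^{\prime}\otimes\Q)\longrightarrow H_{k}$.

Fix a projection $\pi$ of $C^{\prime}\otimes\Q$ onto its homology, and an
embedding $\iota$ of the homology of $C^{\prime\prime}\otimes\Q$ into its
cycles, both chain maps inducing the identity. The chain map
$(h_{0})_{\#}-\iota f_{\ast}e_{\ast}\pi$ is rationally null-homotopic. The
integrally null-homotopic chain maps form a lattice of full rank in the space
of rationally null-homotopic ones. Hence there are homomorphisms
$s:C_{k}\longrightarrow C_{k+1}$, $k\geq2$, such that
\[
(h_{0})_{\#}+\partial s+s\partial=\iota f_{\ast}e_{\ast}\pi+R,
\]
where $R$ is bounded independently of $f$. The right hand side satisfies the
required estimate.

It remains to realize $s$ by a cellular homotopy starting at $h_{0}$. Take the
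homotopy stationary on $X^{1}$, and proceed by induction. Let $\sigma$ be a
$k$-simplex. The homotopy on $\partial\sigma$ takes values in $X^{k}$, and it
extends to a homotopy of $\sigma$ in $X^{k}$. Modify this extension, relative to
$\partial\sigma$, by pushing small discs of $\sigma$ along paths in $X^{k}$ and
then across the $(k+1)$-simplices of $s(\sigma)$, with their multiplicities and
orientations. The end $h$ of the resulting homotopy has
$h_{\#}=(h_{0})_{\#}+\partial s+s\partial$.
\end{proof}

\subsection{Piecewise Linear Maps and Their Iterates}

\begin{definition}
Let $\rho\geq1$. A piecewise linear (PL) map $g:X\longrightarrow X$ is
$\rho$\emph{-controlled} if, for every $k$ and every $k$-simplex $\sigma$, one
has $g(\sigma)\subset X^{k}$, and $\sigma$ has a subdivision each of whose
simplices is mapped affinely, either into $X^{k-1}$ or with Lipschitz constant
at most $\rho$.
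\end{definition}

\begin{proposition}
\label{PropIter}If $g$ is $\rho$-controlled, there is a constant $C_{g}$ such
that $g^{j}$ is $C_{g}\rho^{j}$-Lipschitz for all $j\geq0$.
\end{proposition}

\begin{proof}
Let $\ell\geq1$ bound the Lipschitz constants of all affine pieces of $g$. Given
$j$, subdivide $X$ so that the following holds for each simplex $\tau$ of the
subdivision and each $i\leq j$: the map $g^{i}$ is affine on $\tau$, it takes
the interior of $\tau$ into the interior of a simplex $\sigma_{i}$ of $X$, and
$g^{i}(\tau)$ lies in one affine piece of $g|_{\sigma_{i}}$. The dimensions of
the $\sigma_{i}$ do not increase, so they drop at most $n$ times. If
$\dim\sigma_{i+1}=\dim\sigma_{i}$, then $g$ is $\rho$-Lipschitz on
$g^{i}(\tau)$. Hence $g^{j}$ is $\ell^{n}\rho^{j}$-Lipschitz on each $\tau$,
and therefore on $X$.
\end{proof}

\begin{proposition}
\label{PropPL}There is a constant $C\geq1$, depending only on $X$, with the
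following property. Let $\nu\geq1$, and let $h$ be a cellular map such that
$h(X^{1})=\{x_{0}\}$ and $\Vert h_{\#}\sigma\Vert_{1}\leq\nu^{k}$ for every
$k$-simplex $\sigma$, $k\geq2$. Then $h$ is homotopic to a $C\nu$-controlled map.
\end{proposition}

\begin{proof}
I modify $h$ on the $k$-simplices, for $k=2,\ldots,n$, by homotopies in $X^{k}$
relative to $X^{k-1}$. Such a homotopy extends to a homotopy of $h$ which
preserves all skeleta, so it does not change $h_{\#}$. I use the fact that a
regular $k$-simplex of edge $1/2$ contains, in its interior, $r$ disjoint regular
simplices of edge $c_{k}r^{-1/k}$, where $c_{k}>0$ depends only on $k$.

\textbf{Case I:} $k=2$. The complex $X^{2}$ is simply connected, so
$\pi_{2}(X^{2},x_{0})$ is the group of $2$-cycles. Fix a basis of it. Represent
the basis elements and their negatives by fixed PL maps of a regular triangle,
taking the boundary to $x_{0}$. For a $2$-simplex $\sigma$, the class of
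$h|_{\sigma}$ is a sum of $O(\nu^{2})$ of these elements. Place rescaled copies
of the corresponding maps on disjoint triangles in $\sigma$, and send the rest
of $\sigma$ to $x_{0}$. This PL map is $O(\nu)$-Lipschitz, and it is homotopic to
$h|_{\sigma}$ in $X^{2}$ relative to $\partial\sigma$.

\textbf{Case II:} $k\geq3$. Write $h_{\#}\sigma=\tau_{1}+\cdots+\tau_{r}$, with
oriented simplices $\tau_{i}$ and $r\leq\nu^{k}$. Let $\sigma^{\prime}$ be the
concentric simplex of half the size in $\sigma$. Choose disjoint regular
simplices $\sigma_{1},\ldots,\sigma_{r}$ in its interior, of edge at least
$c_{k}/\nu$, and map $\sigma_{i}$ onto $\tau_{i}$ by an orientation preserving
similarity. The complement in $\sigma^{\prime}$ of their interiors retracts onto
the union of the spheres $\partial\sigma_{i}$ and of $r-1$ arcs joining them.
Since $X^{k-1}$ is connected, the similarities extend to a map of
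$\sigma^{\prime}$ which takes this complement into $X^{k-1}$. (If $r=0$, use a
constant map.)

This map and $h|_{\sigma}$ have the same class in $H_{k}(X^{k},X^{k-1})$. Since
$X^{k-1}$ is simply connected, the relative Hurewicz theorem shows that they are
homotopic as maps of pairs. Put the restriction of this homotopy to the boundary
on the collar between $\partial\sigma^{\prime}$ and $\partial\sigma$. The result
is a map $\sigma\longrightarrow X^{k}$, homotopic to $h|_{\sigma}$ relative to
$\partial\sigma$. It takes the complement $P$ of the interiors of the
$\sigma_{i}$ into $X^{k-1}$, and it is PL on $\partial P$. By relative
simplicial approximation \cite{z64}, a homotopy in $X^{k-1}$, relative to
$\partial P$, makes it PL on $P$. On each $\sigma_{i}$ its Lipschitz constant is
at most $\nu/c_{k}$.
\end{proof}

\subsection{The Exponent}

\begin{theorem}
\label{TheorMain}Let $M$ be simply connected. For every $\varepsilon>0$ there is
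$c>0$ such that
\[
c\,L^{\alpha(M)-\varepsilon}\leq D_{M}(L)\leq L^{\alpha(M)}\quad\text{for all }L\geq1.
\]
In particular, $\log D_{M}(L)/\log L$ converges to the rational number
$\alpha(M)$.
\end{theorem}

\begin{proof}
The upper bound is Proposition \ref{PropUpper}. For the lower bound, write
$\alpha=\alpha(M)$. By Proposition \ref{PropRat} there is an admissible weight
$E$ with $|E|=\alpha$. Choose an integer $q\geq1$ such that $qE$ has integer
eigenvalues, and let $f_{t}$ be the maps which Proposition \ref{PropReal}
provides for $qE$. Put $\nu:=t^{q}$. Then $f_{t}$ acts as $\nu^{E}$. Its degree
is $\nu^{\alpha}$, and its norm on $H_{k}$ is $O(\nu^{k})$, uniformly in $t$.

By Propositions \ref{PropChain} and \ref{PropPL}, $f_{t}$ is homotopic to a
$C\nu$-controlled map $g_{t}$, where $C\geq1$ \emph{does not depend on} $t$. Fix
$t\equiv1\pmod b$ so large that $\nu>1$ and
\[
\frac{\alpha\log\nu}{\log(C\nu)}\geq\alpha-\varepsilon.
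\]
By Proposition \ref{PropIter}, there is $C^{\prime}\geq1$ such that $g_{t}^{j}$
is a $C^{\prime}(C\nu)^{j}$-Lipschitz self-map of $M$ for all $j$. Its degree is
$\nu^{\alpha j}$. Given $L\geq C^{\prime}$, take the largest $j$ with
$C^{\prime}(C\nu)^{j}\leq L$. Then
\[
D_{M}(L)\geq\nu^{\alpha j}\geq\nu^{-\alpha}(L/C^{\prime})^{\alpha-\varepsilon}.
\]
The identity map takes care of the range $1\leq L\leq C^{\prime}$.
\end{proof}

Together with Theorem \ref{TheorGap}, this gives the following

\begin{corollary}
\label{CorGap}If a simply connected $n$-manifold has an $L$-Lipschitz self-map
$f$ with $|\deg f|>L^{n-1/3}$, for some $L\geq1$, then it is formal.
\end{corollary}

\begin{example}
[Example \ref{ExI}, Part II]The largest degree of an $L$-Lipschitz self-map of
$M_{m}$ is $L^{n-m/(m+2)-o(1)}$. In particular the $M_{m}$ are not formal, and
the denominators of the exponents are unbounded. The $7$-manifold $M_{1}$ has
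exponent $20/3=7-\frac13$ (compare the upper bound for this rational homotopy
type in \cite{bgm24}). For $r\geq2$, the product $M_{1}\times S^{r}$ retracts
onto $M_{1}$, so it is not formal either. The sum of optimal weights on the two
factors is admissible, whence $\alpha(M_{1}\times S^{r})=7+r-\frac13$. So the
constant $\frac13$ in Theorem \ref{TheorGap} and Corollary \ref{CorGap} is sharp
for $n=7$ and for every $n\geq9$.
\end{example}

\section{Maps from Other Manifolds\label{SecDom}}

Let $N$ be an $n$-manifold, with arbitrary fundamental group, and let $\Omega$
be its de Rham algebra. Put $A_{\R}:=A\otimes\R$. Fix a linear form $\int_{M}$
on $A_{\R}^{n}$ which vanishes on coboundaries and induces evaluation on the
fundamental class.

\subsection{Transfer of Derivations}

Let $\varphi:A_{\R}\longrightarrow\Omega$ be a morphism of DG algebras. A
\emph{closed derivation along }$\varphi$ is a cochain map $\theta:A_{\R}
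\longrightarrow\Omega$ of degree $0$ such that $\theta(ab)=\theta(a)\varphi
(b)+\varphi(a)\theta(b)$. The next proposition uses Poincar\'{e} duality at the
level of DG modules, as Milivojevi\'{c}, Stelzig and Zoller do in their proof that
formality descends along maps of non-zero degree \cite{msz23}.

\begin{proposition}
\label{PropTransfer}Let $\theta$ be a closed derivation along $\varphi$. There
is a closed derivation $\eta$ of $A_{\R}$ such that
\[
\int_{M}\eta(a)\,b=\int_{N}\theta(a)\,\varphi(b)
\]
for all cocycles $a,b\in A_{\R}$ of complementary degrees.
\end{proposition}

\begin{proof}
Let $Q$ be the dual DG module of $A_{\R}$, shifted so that
$Q^{k}=\mathrm{Hom}(A_{\R}^{n-k},\R)$. The algebra acts by
$(\lambda a)(b)=\lambda(ab)$. The formulas
\[
P_{M}(a)(b):=\int_{M}ab,\qquad P_{N}(\omega)(b):=\int_{N}\omega\,\varphi(b)
\]
define morphisms of DG $A_{\R}$-modules $P_{M}:A_{\R}\longrightarrow Q$ and
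$P_{N}:\Omega\longrightarrow Q$. By Poincar\'{e} duality, $P_{M}$ is a
quasi-isomorphism.

Derivations of $A_{\R}$ with values in a DG module are the same as homomorphisms
from the module of K\"{a}hler differentials $A_{\R}\otimes V$. This module is
semifree, so the complex of derivations preserves quasi-isomorphisms of the
coefficients \cite[Proposition 6.4]{fht01}. Hence the cocycle $P_{N}\circ\theta$
is cohomologous to $P_{M}\circ\eta$ for some closed derivation $\eta$ of
$A_{\R}$. Cohomologous derivations are homotopic as cochain maps. So
$P_{N}\theta(a)-P_{M}\eta(a)$ is a coboundary in $Q$, and it vanishes on the
cocycle $b$.
\end{proof}

\subsection{A Power Saving for Non-Formal Targets}

I use three standard facts of real algebraic geometry \cite{bcr98,vdd98}. The
supremum of a semialgebraic family of bounded sets of reals is a semialgebraic
function of the parameter. A semialgebraic family of non-empty sets has a
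semialgebraic section. Finally, a semialgebraic function of $L$ is given, for
large $L$, by a convergent Puiseux series in $1/L$.

\begin{theorem}
\label{TheorDom}Let $M$ be simply connected and not formal, and let $N$ be any
$n$-manifold. There are a rational number $\beta<n$ and a constant $C$ such that
every $L$-Lipschitz map $f:N\longrightarrow M$, $L\geq1$, has
$|\deg f|\leq CL^{\beta}$.
\end{theorem}

\begin{proof}
Let $\varphi_{z}$, $z\in Z$, be the family of Proposition \ref{PropFam}. Denote
by $\Phi_{z}^{k}$ the map induced by $\varphi_{z}$ on $H^{k}(M;\R)$. Define
$\deg z$ by $\int_{N}\varphi_{z}(a)=\deg z\cdot\int_{M}a$ for cocycles $a$ of
degree $n$. Both depend polynomially on $z$. Put
\[
F(L):=\sup\{|\deg z|:z\in Z,\ \Vert\Phi_{z}^{k}\Vert\leq L^{k}\text{ for }1\leq k\leq n\}.
\]
This is a non-decreasing semialgebraic function, and $F(L)=O(L^{n})$. By
(\ref{Basic}) there is a constant $C_{0}$ such that $|\deg f|\leq F(C_{0}L)$ for
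every $L$-Lipschitz map $f$. Either $F(L)=O(L^{\beta})$ for some rational
$\beta<n$, and the theorem follows, or $F(L)>cL^{n}$ for some $c>0$ and all
large $L$. I show that in the second case $M$ is formal.

Choose a semialgebraic curve $z(L)$ in $Z$, defined and differentiable for large
$L$, such that
\[
|\deg z(L)|\geq cL^{n},\qquad\Vert\Psi^{k}(L)\Vert\leq1\quad(1\leq k\leq n),
\qquad\text{where }\Psi^{k}(L):=L^{-k}\Phi_{z(L)}^{k}.
\]
The entries of $\Psi^{k}$ are bounded Puiseux series in $1/L$. Hence
$L\,\partial_{L}\Psi^{k}\longrightarrow0$ as $L\longrightarrow\infty$.

The derivative $L\,\partial_{L}\varphi_{z(L)}$ is a closed derivation along
$\varphi_{z(L)}$. Divide it by $\deg z(L)$ and apply Proposition
\ref{PropTransfer}. This gives a closed derivation of $A_{\R}$, which induces an
element $E_{L}\in\mathfrak{g}\otimes\R$ by Remark \ref{RemExt}. For
$a\in H^{k}(M;\R)$ and $b\in H^{n-k}(M;\R)$,
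\begin{align*}
\int_{M}E_{L}(a)\,b  &  =\frac{1}{\deg z(L)}\int_{N}L\,\partial_{L}(L^{k}\Psi^{k}a)\cdot L^{n-k}\Psi^{n-k}b\\
&  =k\int_{M}ab+\frac{L^{n}}{\deg z(L)}\int_{N}(L\,\partial_{L}\Psi^{k}a)\cdot\Psi^{n-k}b.
\end{align*}
The last term tends to $0$. By Poincar\'{e} duality, $E_{L}$ converges to the
endomorphism $E$ which is multiplication by $k$ on $H^{k}$. The linear subspace
$\mathfrak{g}\otimes\R$ is closed, so it contains $E$. Since $E$ is defined over
$\Q$, it belongs to $\mathfrak{g}$. Thus $E$ is an admissible weight with
$|E|=n$, and $M$ is formal by Theorem \ref{TheorGap}.
\end{proof}

\appendix

\section{A Finite Dimensional Family of Morphisms\label{ApFam}}

The notations are those of Section \ref{SecDom}.

\begin{proposition}
\label{PropFam}There are a real algebraic set $Z$ and DG algebra morphisms
$\varphi_{z}:A_{\R}\longrightarrow\Omega$, $z\in Z$, such that

\begin{enumerate}
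\item for every $a\in A_{\R}$, the form $\varphi_{z}(a)$ is a polynomial function
of $z$ with values in a finite dimensional subspace of $\Omega$, and

\item every DG algebra morphism $A_{\R}\longrightarrow\Omega$ induces the same
map in cohomology as some $\varphi_{z}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a linear operator $h$ of degree $-1$ on $\Omega$ such that
$dh\omega=\omega$ for all exact $\omega$. Let $v_{1},\ldots,v_{m}$ be a
homogeneous basis of $V^{\leq n}$, in order of increasing degree. Let
$z=(z_{1},\ldots,z_{m})$, where $z_{i}$ is a harmonic form of the same degree as
$v_{i}$. Define a morphism of graded algebras recursively by
\[
\varphi_{z}(v_{i}):=z_{i}+h\varphi_{z}(dv_{i}),\qquad\varphi_{z}(V^{>n}):=0.
\]
Property (1) is clear. It shows that the equations $d\varphi_{z}(v_{i})
=\varphi_{z}(dv_{i})$ define a real algebraic set $Z$. For generators of degree
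$>n$ the corresponding equations hold trivially, so $\varphi_{z}$ is a DG
morphism for $z\in Z$.

Now let $\varphi$ be any DG morphism. The forms $\varphi(v_{i})-h\varphi(dv_{i})$
are closed, and $\varphi$ belongs to the family if they are all harmonic. Suppose
that those preceding the $i$-th are harmonic, and write the $i$-th as a harmonic
form plus $d\omega$. It is enough to find a morphism homotopic to $\varphi$ which
agrees with it on $v_{1},\ldots,v_{i-1}$ and takes $v_{i}$ to
$\varphi(v_{i})-d\omega$.

On $\Omega\otimes\Lambda(\tau,d\tau)$, where $\tau$ has degree $0$, let $I$ be
integration from $0$ to $\tau$, with signs such that
$d\circ I+I\circ d=\mathrm{id}-\mathrm{ev}_{\tau=0}$. Define an algebra morphism
$\chi:A_{\R}\longrightarrow\Omega\otimes\Lambda(\tau,d\tau)$ recursively by
\[
\chi(v_{i}):=\varphi(v_{i})+I\chi(dv_{i})-d(\tau\omega),\qquad
\chi(v):=\varphi(v)+I\chi(dv)
\]
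for every other generator $v$. By induction on the degree, $\chi$ commutes with
$d$ and restricts to $\varphi$ at $\tau=0$. The terms $I\chi(dv)$ vanish for
$v=v_{1},\ldots,v_{i}$. So the restriction of $\chi$ to $\tau=1$ is the required
morphism.
\end{proof}

\end{document}
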